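\documentclass[10pt,conference]{IEEEtran}

\usepackage[cmex10]{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Cc}{\mathcal{C}}

\title{Rate-Compatible Polar Codes for All Channels \\ and Their Optimal Scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A rateless polar code is constructed that achieves the capacity of every binary memoryless symmetric channel at every block length. Its $k$ information bits are recovered from the first $n$ outputs of a channel $W$, by successive cancellation in near-linear time, whenever $nI(W)\ge k+k^{2/3+o(1)}$. No ordering of the channels is assumed. It is shown that the exponent $2/3$ cannot be lowered by successive decoders built on small kernels, even with lists of subexponential size. For a fixed family of channels with distinct capacities, the overhead is reduced to $k^{1/2+\delta}$ for any $\delta>0$, and no code has a smaller exponent in general. The scaling exponents in the two settings are therefore $3$ and $2$. The previous bound for non-degraded families grows with the number of channels.
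\end{abstract}

\section{Introduction}

Ar{\i}kan's polar codes \cite{Arikan} achieve the capacity of any binary memoryless symmetric (BMS) channel under successive cancellation (SC) decoding. Their information set is tuned to one channel and one block length. This is an obstacle for hybrid ARQ with incremental redundancy, where the transmitter does not know the channel and extends the codeword until decoding succeeds. Such systems need a {\it rate-compatible} family of codes. Ideally they would use a {\it rateless} code in which every prefix works on every channel that can support its rate.

Hong, Hui and Mari\'c \cite{HHM} proved that capacity-achieving rate-compatible polar codes exist for any $K$ successively degraded channels. A similar scheme was found independently by Li et al.\ \cite{Li}. Mondelli et al.\ \cite{MHMHH} removed the degradation assumption, at a cost in the {\it scaling exponent}, that is, the number $\mu$ for which the gap to capacity decays as $n^{-1/\mu}$. If the constituent codes have exponent $\mu$, their bound for the family is $\mu+K-1$. For a single channel, Ar{\i}kan's codes have $\mu\le 4.714$ \cite{MHU}. Large kernels bring $\mu$ arbitrarily close to $2$ \cite{Fazeli,GRY,WD}, which is optimal \cite{PPV}. These codes depend on the channel. Even when the kernel can be shared between channels \cite{WG}, the information set cannot. A recent practical design for arbitrary nested lengths is evaluated by simulation in \cite{Zhang}.

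Standard polar codes are not universal under SC decoding \cite{HKU}. Universal variants were given by Hassani and Urbanke \cite{HU} and by \c{S}a\c{s}o\u{g}lu and Wang \cite{SW}. Random puncturing acts as an erasure channel, so such codes can also be made rate-compatible. The staircase of \cite{HU} turns polar codes of length $n$ and gap $\epsilon$ into a universal code of length about $n^2\log n/\epsilon$, which gives the exponent $2\mu+1\ge5$. Spatially coupled codes are also universal \cite{KRU} and have rateless versions \cite{AU}, and a heuristic argument suggests an exponent near $3$ for them \cite{MHUasym}. We know of no proof of an exponent below $5$ for an efficiently decodable universal code.

In this paper, we construct one linear rateless code that has scaling exponent $3$ on all BMS channels and at all lengths. It is natural to ask for the exponent $2$ instead. We show that this is impossible for successive decoders built on small kernels, and that $3$ is the exact value for them. We also show that $2$ is attainable in the setting of \cite{HHM,MHMHH}, for any number of channels and without degradation.

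Several ingredients come from earlier work. Shifting copies of a polar transform against each other is the idea of \cite{HU,SW}. Random kernels are taken from \cite{Fazeli,GRY,WD}, and leaving polarized bits unprocessed from \cite{WDlog}. Treating punctured bits as erasures and concatenating retransmissions in parallel are from \cite{HHM}. Chains that are decoded in opposite directions appear in \cite{MHSU}. Our main construction differs in that the same copies serve both for shifting and for polarization at the optimal speed.

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:blocks} collects three building blocks. Section~\ref{sec:main} states the results and explains the idea. The code and its decoder are defined in Section~\ref{sec:constr}. Section~\ref{sec:proofs} contains the proofs, and Section~\ref{sec:concl} concludes.

\section{Preliminaries}\label{sec:prelim}

\subsection{Rate-Compatible Codes}

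Logarithms are to base $2$, $[n]=\{1,\dots,n\}$, and $U^i=(U_1,\dots,U_i)$. Codes with $k$ information bits and lengths $\bar n_1<\dots<\bar n_K$ are {\it rate-compatible} if, for every message, each codeword is a prefix of the next. A linear {\it rateless code} is an infinite sequence of linear forms in the information bits. Any $K$ of its prefixes are rate-compatible. The {\it overhead} of a code of length $n$ on a channel $W$ is $nI(W)-k$. For fixed $W$, an overhead of $k^{1-1/\mu}$ corresponds to the scaling exponent $\mu$.

The receiver knows the channel. Complexity is the number of arithmetic operations once the code and its decoding schedule are stored. We work with BMS channels. A shared uniform dither turns any binary-input channel into a BMS channel whose capacity is the symmetric capacity. For finitely many channels, the dither can be fixed by averaging.

\subsection{Polar Codes}

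Let $X$ be uniform on $\F^N$ and let $Y$ be the channel output. A {\it transform} is an invertible linear map $X\mapsto(U_1,\dots,U_N)$ with ordered outputs. It may be random, in which case its description $\omega$ is independent of $(X,Y)$ and known to the receiver. The {\it past} of $U_i$ is $(U^{i-1},Y,\omega)$. The {\it bias} of $U_i$ is
\[
D=|\Pr(U_i=0\mid\text{past})-\Pr(U_i=1\mid\text{past})|,
\]
and its {\it type} is the law of $D$. The case $N=1$ defines the bias $D_W$ of a channel $W$. With $h_2$ the binary entropy function, put
\[
\Phi(x)=1-h_2\Big(\frac{1-x}{2}\Big)=\sum_{j\ge1}\alpha_jx^{2j}.
\]
Here $\alpha_j=1/(2j(2j-1)\ln2)$, so $\sum_j\alpha_j=1$ and $\alpha_1>0.72$. The entropy of a bit given its past is $H=1-\E\Phi(D)$. We also use $Z=\E\sqrt{1-D^2}$ and $B=\E D^2$, which satisfy
\begin{equation}\label{eq:HZB}
Z^2\le H\le Z,\qquad \alpha_1B\le1-H\le B .
\end{equation}

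For a fixed transform, the SC error probability is at most the sum of the entropies of the information bits. On BMS channels it does not depend on the frozen values, which we set to zero. Degrading a channel can only increase the entropies. These facts remain true when different coordinates see different BMS channels.

One Ar{\i}kan step on two independent bits of the same type gives
\begin{equation}\label{eq:step}
\begin{aligned}
Z^+&=Z^2, & Z^-&\le2Z-Z^2,\\
B^-&=B^2, & B^+&\le2B-B^2 .
\end{aligned}
\end{equation}
The first line is from \cite{Arikan}. For the second, let $a,b$ be the squared input biases. The minus output has squared bias $ab$. For $ab<1$, the squared bias of the plus output has mean $(a+b-2ab)/(1-ab)\le a+b-ab$.

An output of Ar{\i}kan's transform of length $2^\nu$ is indexed by its {\it path} in $\{+,-\}^\nu$. The {\it squaring} steps are the plus steps for $Z$ and the minus steps for $B$.

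\begin{lemma}\label{lem:arikan}
Apply Ar{\i}kan's transform of length $Q=2^\nu$ to independent bits of one type. Let $z$ be their parameter $Z$, or their parameter $B$.

(a) If $Qz\le1/2$, every output with at least $w$ squaring steps has parameter at most $2^{-2^w}$. There are at most $(\nu+1)^w$ other outputs.

(b) For large $Q$, there is a fixed set of $\lceil Q/5\rceil$ outputs whose parameter is at most $2^{-Q^{1/3}}$ whenever $z\le3/4$.
\end{lemma}
\begin{IEEEproof}
See Section~\ref{pf:lemmas}.
\end{IEEEproof}

\section{Building Blocks}\label{sec:blocks}

\begin{definition}
Take independent transforms on disjoint sets of coordinates. A {\it merge} partitions their outputs into groups, with at most one output of each transform in a group. The bit that a transform contributes to a group of two or more is selected by a rule depending only on that transform's description. An invertible matrix, called a {\it gate}, is applied to each group. The groups are listed in an order consistent with every transform. A bit that forms a group by itself {\it passes through}.
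\end{definition}

\begin{lemma}\label{lem:merge}
In a merge, the inputs of a gate are independent given the past of its first output. Their biases are independent and have the same laws as before the merge. Hence the output types depend only on the gate and the input types, and the gate conserves total entropy.
\end{lemma}

The next lemma says that a random gate has a short transition whose position depends only on the total entropy. Related statements for identical channels appear in \cite{GRY,WD}.

\begin{lemma}\label{lem:kernel}
Apply a uniformly random invertible $\ell\times\ell$ gate to independent bits of total entropy $h$, and let $H_i$ be the output entropies. For $0<y\le\ell$, put $\epsilon=c_1(\ell/y)2^{-y^2/(c_1\ell)}$, where $c_1$ is an absolute constant. Then, for integers $0\le j\le\ell$,
\begin{align*}
\textstyle\sum_{i\le j}(1-H_i)&\le\epsilon\quad\text{if } j\le h-y,\\
\textstyle\sum_{i>j}H_i&\le\epsilon\quad\text{if } j\ge h+y .
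\end{align*}
\end{lemma}

The last lemma allows a union bound over all channels. Part (b) is a variant of the entropy bound for Laplace transforms in \cite{GLW}.

\begin{lemma}\label{lem:net}
(a) Let $U$ be a fixed linear function of $X$. Let the coordinates see independent BMS channels, with coordinate $j$ seeing $V$. Let $Y_{\sim j}$ be the other outputs and $D_j$ the bias of $X_j$ given $(U,Y_{\sim j})$. Then
\[
H(U|Y)=H(U|Y_{\sim j})-\E\Phi(D_jD_V),
\]
where $D_j$ and $D_V$ are independent.

(b) For $0<\epsilon<1/2$, the BMS channels can be split into $2^{O(\log^3(1/\epsilon))}$ cells such that, for $V,V'$ in one cell and all $x\in[0,1]$, we have $|\E\Phi(xD_V)-\E\Phi(xD_{V'})|\le\epsilon$.
\end{lemma}

Lemmas~\ref{lem:merge}--\ref{lem:net} are proved in Section~\ref{pf:lemmas}.

\section{Main Results}\label{sec:main}

The first theorem replaces the finite family of channels in \cite{HHM,MHMHH} by all channels, and the $K$ prescribed lengths by all lengths.

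\begin{theorem}\label{thm:rateless}
There is a function $g(k)=k^{2/3+o(1)}$ such that, for every large $k$, some linear rateless code with $k$ information bits has the following property. For every $n$ and every BMS channel $W$ with
\[
nI(W)\ge k+g(k),
\]
SC decoding from the first $n$ outputs has block error probability at most $2^{-\log^2k}$. Encoding and decoding take $nk^{o(1)}$ operations.

If the property is required only for $n\le N_0$, where $N_0=O(k)$, then a mother code of length at most $N_0+k^{2/3}$ suffices, and the complexity is $O(k\log\log k)$.
\end{theorem}
\begin{IEEEproof}
See Section~\ref{pf:rateless}.
\end{IEEEproof}

The code is drawn from an explicit ensemble, and a random draw succeeds with probability $1-o(1)$. No bit-channel reliabilities have to be computed.

For the converse we need a model of the decoder. Let $\Cc\subseteq\F^N$ be a linear code and let $u_1,\dots,u_N$ be an ordered basis of the linear forms on $\F^N$. Write $\Vc_t$ for the span of $u_1,\dots,u_t$, and $\Sc_t=\Vc_t\cap\Cc^\perp$ for the parity checks in it. As in \cite{Arikan}, we average over frozen values, so $X$ is uniform on $\F^N$ and the receiver is told the values of the parity checks.

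\begin{definition}\label{def:local}
A {\it successive decoder with list size $L$} computes, for each $t$, at most $L$ candidates for $(u_1(X),\dots,u_t(X))$ from $Y$ and the values of the checks in $\Sc_t$. It succeeds if every list contains the true value.

The basis is {\it $(\beta,\ell)$-local} if there are $\beta$ disjoint blocks of at most $\ell$ coordinates, each supporting two independent forms $v_1,v_2$, such that:

(i) some coordinate $x_j$ occurs in $v_1$ and is not in $\langle v_1,v_2\rangle$;

(ii) for every $t$, the restriction of $u_t$ to the block lies in $\langle v_1\rangle$ if $v_1\notin\Vc_{t-1}$, and lies in $\langle v_1,v_2\rangle$ if $\langle v_1,v_2\rangle\not\subseteq\Vc_{t-1}$.
\end{definition}

SC and SC list decoding \cite{TV} are successive decoders, also with dynamic frozen bits or a CRC. Condition (ii) says that the first two outputs of a bottom-layer kernel are decided in order, before its later outputs are used. It is preserved by merges, because a gate uses only the next form of each transform. Condition (i) holds whenever $v_1$ has weight at least three. For example, Ar{\i}kan's transform is $(N/4,4)$-local, with $v_1=x_1+x_2+x_3+x_4$ and $v_2=x_3+x_4$. So is everything obtained from copies of it by merges, however large the later gates are.

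\begin{theorem}\label{thm:converse}
Fix $I\in(0,1)$ and $\epsilon\in(0,1/12)$. Consider linear codes of length $N\to\infty$ and dimension $k$ such that:

(a) on the binary symmetric channel (BSC) of capacity $I$, maximum-likelihood decoding fails with probability at most $1/10$;

(b) on the binary erasure channel (BEC) of capacity $I$, some successive decoder with an $(N^{1-o(1)},o(\log N))$-local basis and list size $L\le2^{N^{1/3-\epsilon}}$ fails with probability at most $1/10$.

Then $NI-k\ge N^{2/3-2\epsilon}$ for all large $N$.
\end{theorem}
\begin{IEEEproof}
See Section~\ref{pf:converse}.
\end{IEEEproof}

The mother code in the second part of Theorem~\ref{thm:rateless} is $(N/4,4)$-local. With $N_0=\lceil(k+g(k))/I\rceil$, it meets this bound up to a factor $N^{o(1)}$ as $\epsilon\to0$. Thus the best scaling exponent of a universal code in this class is exactly $3$.

The two channels in Theorem~\ref{thm:converse} have equal capacities. For a fixed family with distinct capacities, as in \cite{HHM,MHMHH}, the obstruction disappears.

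\begin{theorem}\label{thm:finite}
Let $W_1,\dots,W_K$ be any BMS channels with $I(W_1)>\dots>I(W_K)>0$, and let $\delta>0$. For every large $k$, there are rate-compatible linear codes of lengths $\bar n_1<\dots<\bar n_K$ with
\[
\bar n_iI(W_i)\le k+O(k^{1/2+\delta}),\qquad i\in[K].
\]
The $i$-th code is decoded on $W_i$ by a sequence of SC decoders with error probability $\exp(-k^{\Omega(1)})$. Encoding and decoding take $O(k\log k)$ operations. The constants depend on the channels and on $\delta$.
\end{theorem}
\begin{IEEEproof}
See Section~\ref{pf:finite}.
\end{IEEEproof}

On a channel of positive dispersion, every code with small error probability has overhead $\Omega(\sqrt k)$ \cite{PPV}. The exponent in Theorem~\ref{thm:finite} is therefore optimal.

\subsection{Main Idea}

By Lemma~\ref{lem:kernel}, a random gate of size $\ell$ leaves about $\sqrt\ell$ outputs undecided. Their individual entropies depend on the channel, so an ordinary second level would need a channel-dependent information set. Their sum, however, is almost independent of the channel. We therefore shift the copies so that every gate of the next level receives each undecided output equally often.

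Each level multiplies the number of copies by $\ell$ and the undecided fraction by about $\ell^{-1/2}$. With $R$ copies in all, about $k/\sqrt R$ bits stay undecided, and the shifts waste about $R$ bits at the boundary. The two losses balance at $R=k^{2/3}$.

A gate that is small enough for exhaustive decoding does not polarize its outer outputs completely. Their residual entropy depends on the channel, and it would eventually destroy the balance. We thus work in rounds. During a round, Ar{\i}kan gates concentrate this residue into a few bits. At the end of the round, those bits rejoin the undecided ones, and a random shift gives all of them the same type.

The converse reflects the same tradeoff. A partly decoded kernel carries more information on the BSC than on the BEC. With overhead $g$, only about $g$ kernels can be in that state at one time. Decoding then proceeds in about $N/g$ windows, and each window needs a margin of $\sqrt g$ against noise fluctuations. This forces $g\gtrsim N/\sqrt g$.

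\subsection{Example}

Apply one Ar{\i}kan step to consecutive pairs of coordinates of a channel of capacity $1/2$. The entropies alternate between $H^-$ and $H^+$. The pair $(H^-,H^+)$ is $(0.75,0.25)$ for the BEC and about $(0.71,0.29)$ for the BSC. If $\ell$ aligned copies feed a large random gate, its outputs between $0.71\ell$ and $0.75\ell$ are useless on one channel and reliable on the other. Now advance half of the copies by one position:
\[
\begin{array}{cccccc}
 & H^- & H^+ & H^- & H^+ & \cdots\\
H^- & H^+ & H^- & H^+ & H^- & \cdots
\end{array}
\]
Every full column has total entropy $\ell/2$, on every channel of capacity $1/2$. The price is one unused bit per copy.

\section{General Code Construction}\label{sec:constr}

\subsection{Staggered Polar Codes}

Let $k$ be large and put
\begin{gather*}
\lambda=\log\log k,\quad \eta=2^{-\log^7k},\quad w=\lceil7\lambda\rceil,\quad s=\lceil\lambda\rceil .
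\end{gather*}
Let $Q$ and $q$ be the smallest powers of two that are at least $\log^{21}k$ and $\log^{1/5}k$, respectively. Set $r=q\lceil\lambda^3\rceil$ and $\ell=qr$.

A {\it stage} is a random transform whose outputs are labeled {\it good}, {\it bad}, {\it discarded} or {\it open}. It comes with a number $\theta$, the nominal entropy of its open bits, which does not depend on the channel. The initial stage is the identity on $T_0$ coordinates, all open, with $\theta=1-I_0$. The values of $T_0$ and $I_0$ are fixed below.

\begin{definition}
A {\it round} with parameters $(M,T)$ builds a new stage from $M$ independent copies of the current one.
\begin{enumerate}
\item The open bits of each copy are cut into consecutive segments of length $T$, and the remainder is discarded.
\item Corresponding segments of the copies are processed by merges, one segment after another and all by the same rule. The rule turns $MT$ bits into $P$ open bits, $P'$ bad bits and $MT-P-P'$ good bits. Bits that are not open pass through.
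\item A number $\sigma_0$ is drawn uniformly from $\{0,\dots,P-1\}$. The first $\sigma_0$ and the last $P-\sigma_0$ open bits, if there are any, are discarded.
\end{enumerate}
The new nominal entropy is $(MT\theta-P')/P$.
\end{definition}

We use three rules.

{\it Concentrating round.} Here $M=Q_0$ is a power of two and $T=1$. Apply Ar{\i}kan's transform. Outputs with at least $w$ minus steps are bad, and the others are open.

{\it Thinning round.} Here $M=Q$ and $T=1$. Apply Ar{\i}kan's transform. If $\theta\le1/2$, the outputs given by Lemma~\ref{lem:arikan}(b) for $Z$ are good. Otherwise, those given for $B$ are bad. The others are open.

{\it Staggered round.} Here $M=\ell^s$ and $T=2rq^s$. Level $0$ is the current stage. The $A_0=T$ bits of a segment are called {\it active}, and $\theta^{(0)}=\theta$. For $d\in[s]$, level $d$ merges $\ell$ independent copies of level $d-1$, indexed by $(\sigma,c)\in\{0,\dots,r-1\}\times[q]$. Put
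\begin{gather*}
a=\min\big\{\max\{\lfloor\ell\theta^{(d-1)}\rfloor-r/2,\,0\},\ \ell-r\big\},\\
\theta^{(d)}=(\ell\theta^{(d-1)}-a)/r .
\end{gather*}
Each segment is treated as follows.
\begin{itemize}
\item For $t\in[A_{d-1}-r]$, the $(t+\sigma)$-th active bits of all copies $(\sigma,c)$ enter a fresh, uniformly random invertible gate. Its first $a$ outputs are {\it low}, the next $r$ are active, and the rest are {\it high}. Thus level $d$ has $A_d=r(A_{d-1}-r)$ active bits per segment.
\item The $r$ unused active bits of each copy are {\it parked}. Parked bits pass through all remaining levels.
\item For each $\sigma$ and each low or high bit of level $d-1$, its $q$ copies $(\sigma,c)$, $c\in[q]$, enter an Ar{\i}kan gate. The outputs remain low or high, and their paths are extended by $\log q$ steps. A newly created low or high bit has the empty path.
\end{itemize}
The random gates are listed by increasing $t$. Around them, the other bits of the segment are listed for one $\sigma$ at a time, in their order at level $d-1$, with the $q$ copies of a bit adjacent. After level $s$, high bits with at least $w$ plus steps are good, and low bits with at least $w$ minus steps are bad. All other bits of the segment are open.

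The full construction consists of one concentrating round, $J_0=\lceil4\sqrt{\log k}\rceil$ thinning rounds and $J$ staggered rounds. Here $J$ is the largest integer with
\[
R\triangleq Q^{J_0}\ell^{sJ}\le k^{2/3}.
\]
The length is $N=T_0Q_0R$. There are two versions:
\begin{itemize}
\item In the {\it rateless} version, $Q_0$ is the largest power of two not exceeding $k$, and $T_0=\lceil8k/R\rceil$. Then $k^2\le N=O(k^2)$.
\item In the {\it short} version, the concentrating round is omitted, $Q_0=1$ and $T_0=\lceil N_0/R\rceil$. We may assume $N_0\ge k+g(k)$.
\end{itemize}

\begin{proposition}\label{prop:ensemble}
There is $g_0=k^{2/3+O(\log\lambda/\lambda)}$ such that, with $I_0=(k+g_0+1)/N$, the final stage has at least $k$ good bits. On every BMS channel of capacity at least $I_0$, each good bit has entropy at most $\eta$.
\end{proposition}
\begin{IEEEproof}
See Section~\ref{pf:ensemble}.
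\end{IEEEproof}

The mother code carries the message on $k$ good bits and freezes all other bits. Each coordinate receives an independent uniform time stamp in $[0,1]$. The codeword is sent in order of increasing stamps and is then repeated periodically.

\subsection{Sequential Decoding}\label{sec:decoding}

The receiver combines repeated observations of a coordinate and treats unsent coordinates as erased. It then decides the final outputs in order. A gate obtains the likelihoods of its inputs from the gates below it and computes the likelihood of its next output. Once all its outputs are decided, it returns the values of its inputs. By Lemma~\ref{lem:merge}, this is exact SC decoding, and each gate runs once. The encoder inverts each gate once.

A thinning round costs $O(\lambda)$ operations per entering bit. A random gate costs $2^{O(\ell)}$ by enumeration. Since $\ell=(\log k)^{2/5+o(1)}$, a staggered round costs at most $2^{\sqrt{\log k}}$ per entering bit. Each of these rounds multiplies the open fraction by at most $4/5$ (see \eqref{eq:rho}), and $(4/5)^{J_0}\le2^{-\sqrt{\log k}}$. If $N_1$ open bits enter the first thinning round in total, all these rounds together cost $O(N_1\lambda)$. In the short version, this is $O(k\log\log k)$.

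In the rateless version there are $O(k)$ concentrating gates. Each has at most $\Lambda_0=(\log k+1)^w=k^{o(1)}$ outputs that are not frozen, so $N_1=k^{1+o(1)}$. Suppose that $\nu$ coordinates of such a gate have been received. Its SC recursion needs to visit only the $O(\Lambda_0\log k)$ nodes leading to those outputs. Each node holds at most $\nu$ nonzero log-likelihood ratios. Every partial sum, and every code bit, is a parity of at most $\Lambda_0$ bits. The gate therefore costs $(\nu+1)k^{o(1)}$, and the total is $nk^{o(1)}$.

\section{Proofs}\label{sec:proofs}

\subsection{Proofs of Lemmas \ref{lem:arikan}--\ref{lem:net}}\label{pf:lemmas}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:arikan}]
Fix a path. Let $z_t$ be the parameter after $t$ steps and let $y_t=2^{\nu-t}z_t$. By \eqref{eq:step}, a squaring step gives $y_{t+1}\le y_t^2$, and any other step gives $y_{t+1}\le y_t$. Since $y_0\le1/2$ and $\sum_{i<w}\binom{\nu}{i}\le(\nu+1)^w$, part (a) follows.

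The maps $z^2$ and $2z-z^2$ are increasing on $[0,1]$. So the parameters in (b) are bounded by the erasure probabilities obtained from a BEC with erasure probability $3/4$, after exchanging the signs in the case of $B$. By \cite{AT}, the fraction of these that are at most $2^{-Q^{1/3}}$ tends to $1/4$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:merge}]
Given all descriptions, the outputs of the earlier groups are a bijective function of their inputs. These inputs form a prefix of each transform. For a transform that feeds the present gate, this prefix consists of exactly the bits preceding its input. The transforms are independent, which proves the first two claims. Given the past, each input is a known bit plus independent Bernoulli noise with parameter $(1-D)/2$. Linearity and the chain rule give the rest.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:kernel}]
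Let $X$ be the inputs, $Y$ their past, $G$ the gate and $U=XG$. Put $\imath=-\log\Pr(X|Y)$, a sum of $\ell$ independent terms with total mean $h$. Two distinct inputs have the same first $j$ outputs with probability at most $2^{-j}$. Jensen's inequality over $G$ gives
\[
H(U^j|Y,G)\ge-\E\log(2^{-\imath}+2^{-j}).
\]
Consequently,
\begin{align*}
j-H(U^j|Y,G)&\le\E\log(1+2^{j-\imath}),\\
h-H(U^j|Y,G)&\le\E\log(1+2^{\imath-j}).
\end{align*}
The left sides are the two sums in the lemma.

Each term $\xi$ of $\imath$ is nonnegative and satisfies $\E2^{\xi/2}\le\sqrt2$. Hence there is an absolute constant $c_0\ge2$ with $\E2^{\tau(\xi-\E\xi)}\le2^{c_0\tau^2}$ for $|\tau|\le1/4$. Use $\ln(1+z)\le z^\tau/\tau$ with $\tau=y/(2c_0\ell)$. Under the respective condition on $j$, each right side is at most $2^{c_0\tau^2\ell-\tau y}/(\tau\ln2)$, which has the stated form.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:net}]
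(a) Since $Y_j$ is independent of $Y_{\sim j}$, we have $I(U;Y_j|Y_{\sim j})=I(U,Y_{\sim j};Y_j)$. The output $Y_j$ is equivalent to $D_V$ together with the output of a BSC of bias $D_V$. Given $(U,Y_{\sim j},D_V)$, that output has bias $D_jD_V$.

(b) We have $\E\Phi(xD)=\sum_j\alpha_jx^{2j}\E D^{2j}$ and $\sum_{j>m}\alpha_j=O(1/m)$. So it suffices to fix $\E D^{2j}$ to within $\epsilon/2$ for $j=O(1/\epsilon)$. Let $m$ be a power of two with $m/2\le j\le m$, and put $\xi=-2m\ln D$. Then
\[
\E D^{2j}=\sum_{i\ge0}\Big(1-\frac jm\Big)^ic_{m,i},\qquad c_{m,i}=\E\frac{e^{-\xi}\xi^i}{i!},
\]
where $D=0$ contributes zero. The coefficients lie in $[0,1]$, and $0\le1-j/m\le1/2$. Only $O(\log(1/\epsilon))$ values of $m$ and of $i$ matter. Rounding those coefficients to multiples of $\epsilon/8$ defines the cells.
\end{IEEEproof}

\subsection{Proof of Proposition \ref{prop:ensemble}}\label{pf:ensemble}

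{\it Counting.} Consider one segment of a staggered round. We have $T\le A_d\le Tr^d$, so at most $Tr^s$ bits are active at the end. The number of parked bits is
\[
\sum_{d=1}^sr\ell^{s-d+1}\le2r\ell^s=Tr^s .
\]
Level $d$ creates at most $\ell Tr^{d-1}$ low or high bits. At each later level, a bit has $r$ descendants for each extension of its path. Of the possible paths, at most $\Lambda=(s\log q+1)^w$ leave it open. So each creation level contributes at most $\ell Tr^{s-1}\Lambda=q\Lambda Tr^s$ open bits, and
\[
T\le P\le Tr^s(2+sq\Lambda).
\]
Now $\log M=\Theta(\lambda^2)$ and $q^{-s}=M^{-1/2}\lceil\lambda^3\rceil^{s/2}$. Both $\lceil\lambda^3\rceil^{s/2}$ and $2+sq\Lambda$ are $2^{O(\lambda\log\lambda)}$. Therefore
\begin{equation}\label{eq:rho}
\frac{P}{MT}\le(2+sq\Lambda)q^{-s}\le M^{-1/2+O(\log\lambda/\lambda)} .
\end{equation}

The quantities $Q^{J_0}$, $\ell^s$, $2rq^s$ and $\Lambda_0$ are all $k^{o(1/\lambda)}$. Hence $\ell^{sJ}=k^{2/3-o(1/\lambda)}$. At most $T_0R\Lambda_0=O(k\Lambda_0)$ open bits enter the first thinning round in total. By \eqref{eq:rho}, at most $k^{2/3+O(\log\lambda/\lambda)}$ bits are open at the end.

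A thinning or staggered round discards at most $2MT$ bits per copy of the stage it produces. The final stage contains at most $R/M$ such copies. So each of these $O(\log k)$ rounds accounts for at most $2TR$ discarded bits. The concentrating round accounts for at most $\Lambda_0R$. Thus the open and discarded bits number at most some $g_0=k^{2/3+O(\log\lambda/\lambda)}$. This bound does not depend on $I_0$.

{\it Reliability.} A channel of larger capacity can be degraded by erasures, so assume that the capacity equals $I_0$. Let $M_j$ be the parameter $M$ of round $j$. We claim that after round $j$:
\begin{itemize}
\item good bits have $H\le\eta$ and bad bits have $H\ge1-\eta$;
\item all open bits have the same type, and their entropy $h$ satisfies $|h-\theta|\le j\eta M_1\cdots M_j\le N^2\eta$.
\end{itemize}
This holds initially. Assume it holds before a round. Bits that pass through keep their types, so the first claim concerns only the newly labeled bits.

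In the concentrating round, \eqref{eq:HZB} gives $Q_0B\le Q_0I_0/\alpha_1\le1/2$. Lemma~\ref{lem:arikan}(a) applies, and $2^{-2^w}\le\eta$.

In a thinning round, \eqref{eq:HZB} gives $Z\le3/4$ if $\theta\le1/2$, and $B\le3/4$ otherwise. Lemma~\ref{lem:arikan}(b) applies, and $2^{-Q^{1/3}}\le\eta$.

In a staggered round, the types of the active bits have period $r$ at every level. Indeed, if this holds at level $d-1$, then every random gate at level $d$ receives each of the $r$ types exactly $q$ times. A uniformly random gate is invariant under permutations of its inputs. By Lemma~\ref{lem:merge}, all these gates have the same output types.

Let $h^{(d)}$ be the mean entropy over one period, and let $\delta_d=|h^{(d)}-\theta^{(d)}|$. Suppose that $\delta_{d-1}\le1/\ell$. The total input entropy of a gate is $\ell h^{(d-1)}$. By the choice of $a$,
\begin{align*}
a&\le\ell h^{(d-1)}-r/3 &&\text{unless } a=0,\\
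a+r&\ge\ell h^{(d-1)}+r/3 &&\text{unless } a+r=\ell .
\end{align*}
Apply Lemma~\ref{lem:kernel} with $y=r/3$, noting that $r^2/\ell\ge\lambda^3$. The sum of $1-H$ over the low outputs and the sum of $H$ over the high outputs are each at most $\epsilon_0=2^{-\Omega(\lambda^3)}$. Conservation of entropy gives
\[
|rh^{(d)}-(\ell h^{(d-1)}-a)|\le\epsilon_0 ,
\]
so $\delta_d\le q\delta_{d-1}+\epsilon_0$. Since $q^s=2^{O(\lambda^2)}$, we get $\delta_d\le q^s(N^2\eta+s\epsilon_0)\le1/\ell$. The argument therefore continues through all $s$ levels.

By \eqref{eq:HZB}, a new high bit has $Z\le\sqrt{\epsilon_0}$ and a new low bit has $B\le2\epsilon_0$. It then undergoes at most $s\log q$ Ar{\i}kan steps, each on independent bits of equal type. Both $q^s\sqrt{\epsilon_0}$ and $2q^s\epsilon_0$ are below $1/2$, so Lemma~\ref{lem:arikan}(a) proves the first claim.

In every round, all segments have the same input types and follow the same rule. The types of the new open bits thus have period $P$. After the random shift, each open bit has the uniform mixture of these $P$ types. Its entropy $h'$ satisfies
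\[
|Ph'-(MTh-P')|\le MT\eta ,
\]
by conservation and the first claim. Since $P\ge T$, the distance to the new nominal entropy is at most $M(|h-\theta|+\eta)$. This proves the second claim.

{\it Dimension.} The numbers of bits with each label are deterministic. Take a channel of capacity $I_0$. The entropies of all bits sum to $N(1-I_0)$, so there are at most $N(1-I_0)+N\eta$ bad bits. At least $NI_0-1-g_0=k$ bits are therefore good.

\subsection{Proof of Theorem \ref{thm:rateless}}\label{pf:rateless}

Put $g=g_0+4k^{2/3}$. The complexity was bounded in Section~\ref{sec:decoding}. We first fix the randomness and then treat an arbitrary $n$.

For $0\le m\le N$, let
\[
\vartheta_m=\max\{0,\,(1-k^{-1/3})m-k^{2/3}\}/N ,
\]
and let $K_m$ be the set of coordinates with stamp at most $\vartheta_m$. By Bernstein's inequality, $|K_m|>m$ has probability at most $\exp(-k^{1/3})$. So with probability $1-o(1)$, every $K_m$ lies among the first $m$ coordinates sent.

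For BMS channels $V',V''$, let the coordinates in $K_m$ see $V'$ and the others see $V''$. Let $\Sigma(m,V',V'')$ be the resulting sum of the entropies of the information bits, for the realized transform and stamps. Call the triple {\it admissible} if
\[
\vartheta_mI(V')+(1-\vartheta_m)I(V'')\ge I_0 .
\]
Averaged over the stamps, the coordinates see independent uses of one mixture of $V'$ and $V''$, with the component known to the receiver. For an admissible triple, Proposition~\ref{prop:ensemble} gives $\E\Sigma\le N\eta$. Hence $\Pr(\Sigma>\sqrt\eta)\le N\sqrt\eta$.

Take the cells of Lemma~\ref{lem:net}(b) with $\epsilon=2^{-2\log^2k}$. For each $m$ and each pair of cells, choose one admissible triple if there is one. This gives $2^{O(\log^6k)}$ triples. With probability $1-o(1)$, all of them have $\Sigma\le\sqrt\eta$. Fix a realization with this property and the property of the sets $K_m$ above.

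By Lemma~\ref{lem:net}(a), moving the channel of one coordinate within its cell changes each $H(U^i|Y)$ by at most $\epsilon$. So every admissible triple satisfies
\begin{equation}\label{eq:sigma}
\Sigma\le\sqrt\eta+2N^2\epsilon\le2^{-\log^2k}.
\end{equation}

Now let $nI(W)\ge k+g$. After degrading $W$ by erasures, we may assume equality. Write $n=jN+m$ with $1\le m\le N$. Let $W^j$ be the channel formed by $j$ repetitions of $W$, with $W^0$ useless. The first $m$ coordinates see $V'=W^{j+1}$, and the others see $V''=W^j$. We claim that
\begin{equation}\label{eq:total}
mI(V')+(N-m)I(V'')\ge k+g-16 .
\end{equation}

This is clear for $j=0$, the only case in the short version. For $j\ge1$, use \eqref{eq:HZB} and $\Phi(x)\le x^2$ to obtain
\begin{align*}
I(W^{i+1})&=I(W^i)+I(W)-\E\Phi(D_{W^i}D_W)\\
&\ge I(W^i)+I(W)-2iI(W)^2 .
\end{align*}
Thus $I(W^i)\ge iI(W)-(iI(W))^2$. For $i\le j+1$, we have $iI(W)\le2nI(W)/N\le4k/N$. The total loss is at most $16k^2/N\le16$, which proves \eqref{eq:total}.

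By \eqref{eq:total} and the definition of $\vartheta_m$,
\begin{align*}
&N\vartheta_mI(V')+N(1-\vartheta_m)I(V'')\\
&\qquad\ge(1-k^{-1/3})(k+g-16)-k^{2/3}\ge NI_0 .
\end{align*}
So $(m,V',V'')$ is admissible. The pattern of channels defining $\Sigma$ is a degraded version of the actual one. The error probability is therefore bounded by \eqref{eq:sigma}.

\subsection{Proof of Theorem \ref{thm:converse}}\label{pf:converse}

Put $g=NI-k$, and suppose that $g<N^{2/3-2\epsilon}$ along a subsequence. Let $f_t=\dim\Sc_t$ and $U_t=u_t(X)$. We use the following fact twice. A function $F$ of $N$ independent bits that changes by at most one with each bit has variance at most $N/4$, by the Efron--Stein inequality. By Chebyshev's inequality,
\begin{equation}\label{eq:conc}
\Pr(F\le y)\ge1/2\quad\Longrightarrow\quad\E F\le y+\sqrt N .
\end{equation}

{\it Step 1: the BEC.} Let $\phi_t$ and $\phi'_t$ be the ranks of $\Vc_t$ and $\Sc_t$ restricted to the erased coordinates. Given $Y$ and the checks in $\Sc_t$, the vector $U^t$ is uniform on an affine space of dimension $\phi_t-\phi'_t$. Put $\kappa=\log L+2$, and let $\Gc$ be the event that $\phi_t-\phi'_t\le\kappa$ for all $t$. For an erasure pattern outside $\Gc$, the decoder succeeds with probability at most $1/4$. Hence $\Pr(\Gc)\ge0.86$.

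Let $\psi_t=f_t-\phi_t$. For $t<t'$, we have $\phi'_{t'}\le\phi_t+f_{t'}-f_t$. So on $\Gc$,
\begin{equation}\label{eq:drop}
\psi_{t'}-\psi_t\ge-\kappa\qquad\text{for all } t<t' .
\end{equation}
In particular $\phi_t\le f_t+\kappa$ on $\Gc$, and \eqref{eq:conc} gives
\begin{equation}\label{eq:bec}
H_{\rm BEC}(U^t|Y)=\E\phi_t\le f_t+\kappa+\sqrt N .
\end{equation}

{\it Step 2: the BSC.} We use a blowing-up argument (cf.\ \cite{Marton}). Let $e$ be the noise vector, $p$ the crossover probability and $S$ a parity-check matrix of $\Cc$. Choose a minimum-weight leader in each coset. By (a), $e$ is a leader with probability at least $0.9$. Let $e'$ be a leader nearest to $e$. By \eqref{eq:conc}, the mean weight of $e+e'$ is at most $\sqrt N$, so
\[
H(e+e')\le Nh_2(N^{-1/2})=O(\sqrt N\log N).
\]
The pair $(Se,e+e')$ determines $Se'$, hence $e'$, hence $e$. Thus $H(Se)\ge N(1-I)-O(\sqrt N\log N)$. Passing from all checks to those in $\Sc_t$ removes at most $N-k-f_t$ bits of entropy. Therefore
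\begin{equation}\label{eq:bsc}
H_{\rm BSC}(U^t|Y)\ge f_t-g-O(\sqrt N\log N).
\end{equation}

{\it Step 3: few blocks are partly decoded.} For a block $b$, let $t_b$ be the first $t$ with $v_1\in\Vc_t$. Let $t'_b$ be the first $t$ with $v_1,v_2\in\Vc_t$. By (ii), $t_b<t'_b$. Call $b$ {\it partial} at time $t$ if $t_b\le t<t'_b$.

Fix $t$, and replace the BEC by the BSC one coordinate at a time. Put $\varrho=1-2p$, so that $\Phi(\varrho)=I$. By Lemma~\ref{lem:net}(a), the replacement at coordinate $j$ lowers $H(U^t|Y)$ by $\E[\Phi(D_j\varrho)-\Phi(D_j)\Phi(\varrho)]$. Moreover,
\begin{align}
\Phi(xy)-\Phi(x)\Phi(y)&=\sum_{i<i'}\alpha_i\alpha_{i'}(x^{2i}-x^{2i'})(y^{2i}-y^{2i'})\nonumber\\
&\ge\alpha_1\alpha_2x^2(1-x^2)y^2(1-y^2).\label{eq:comb}
\end{align}
This is a quantitative form of an extremal property from information combining \cite{SSZ}. In particular, no replacement raises the entropy.

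In each partial block, replace the coordinate $j$ from (i) last. At that moment, the rest of the block sees the BSC. Since $v_1\in\Vc_t$, the value of $v_1$ and the other outputs of the block give an estimate of $X_j$ with correlation at least $\varrho^{\ell}$. Hence $\E D_j^2\ge\varrho^{2\ell}$.

By (i), there is also a vector $z$ on the block with $z_j=1$ and $v_1(z)=v_2(z)=0$. It can be taken of weight at most three. By (ii), adding $z$ to $X$ preserves $U^t$. It flips $X_j$ and changes the likelihood of $Y_{\sim j}$ by a factor of at most $((1-p)/p)^2$. The posterior odds of $X_j$ are bounded by this factor, so $1-D_j^2\ge(p/(1-p))^2$ always.

By \eqref{eq:comb}, each partial block contributes at least $\Omega(\varrho^{2\ell})=N^{-o(1)}$ to $H_{\rm BEC}(U^t|Y)-H_{\rm BSC}(U^t|Y)$. Compare this with \eqref{eq:bec} and \eqref{eq:bsc}. For large $N$, at most
\[
m\triangleq\lceil N^{2/3-\epsilon}\rceil
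\]
blocks are partial at any time.

{\it Step 4: every window needs a margin.} At most $m$ blocks share a value of $t_b$. Starting from $0$, we can therefore cut consecutive windows $(t,t']$, each containing $t_b$ for between $2m$ and $3m$ blocks. There are at least $\lfloor\beta/(3m)\rfloor=N^{1/3+\epsilon-o(1)}$ windows. In each window, at least $m$ blocks satisfy $t<t_b<t'_b\le t'$.

In such a block, choose coordinates $j,j'$ so that $x_j$ occurs in $v_1$ and the restrictions of $v_1,v_2$ to $\{j,j'\}$ are independent. On the BEC, call the block {\it free} if $j$ is erased and no coordinate of the block outside $\{j,j'\}$ is erased. Blocks are free independently, each with probability at least $\pi=(1-I)I^\ell=N^{-o(1)}$.

In a free block, erasing $j'$ does not affect $\phi_t$. Indeed, $\Vc_t$ involves the block only through $v_1$, and $j$ is already erased. On the other hand, erasing $j'$ raises $\phi_{t'}$ by exactly one. This is because $\Vc_{t'}$ contains a form on the block that involves $j'$ but not $j$.

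Condition on the whole erasure pattern except the coordinates $j'$ of the free blocks. Then $\psi_{t'}-\psi_t$ is a constant minus a binomial variable with one trial per free block. With probability $1-o(1)$, there are at least $m\pi/2$ trials, and each value then has probability $O(1/\sqrt{m\pi})$. So for a small constant $c>0$ and $x=c\sqrt{m\pi}=N^{1/3-\epsilon/2-o(1)}$,
\[
\Pr(|\psi_{t'}-\psi_t|\le x)\le0.11 .
\]
Since $\kappa=o(x)$, this and \eqref{eq:drop} give
\[
\E[1_{\Gc}(\psi_{t'}-\psi_t)]\ge0.75x-\kappa\ge x/2 .
\]

Sum over the windows, and use \eqref{eq:drop} after the last one. This yields $\E[1_\Gc\psi_N]\ge N^{2/3+\epsilon/2-o(1)}$. However, $\psi_N$ is $N-k$ minus the number of erasures. It has mean $g$ and variance at most $N/4$. Hence $\E[1_\Gc\psi_N]\le N^{2/3-2\epsilon}+\sqrt N$, a contradiction.

\subsection{Proof of Theorem \ref{thm:finite}}\label{pf:finite}

We use the following result \cite[Theorem~1.1]{GRY}. Let $W$ be a BMS channel, let $0<\alpha<1/36$, and let $\ell$ be a large enough power of two. There are polar codes with $\ell\times\ell$ kernels and lengths $n=\ell^t\to\infty$ that have rate at least $I(W)-n^{-1/2+18\alpha}$, error probability at most $\exp(-n^\alpha)$, and encoding and decoding complexity $O(n\log n)$. Choose $\alpha$ so that $\gamma\triangleq1/2+18\alpha\le1/2+\delta$. Write $I_i=I(W_i)$ and $H_i=1-I_i$.

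A {\it nested system} of length $n$ for $(W_1,\dots,W_j)$ consists of lists $S_1\subseteq\dots\subseteq S_j$ of linear forms on $\F^n$ such that:
\begin{enumerate}
\item $|S_i|\le nH_i+O(n^\gamma)$;
\item every word $x$ can be recovered from $S_i(x)$ and its output on $W_i$, with error probability $\exp(-n^{\Omega(1)})$;
\item $S_1$ extends to an invertible linear map;
\item the forms, the decoders, that map and its inverse can be computed in $O(n\log n)$ operations.
\end{enumerate}
By Fano's inequality, $|S_i|\ge nH_i-2$ for large $n$. We show by induction on $j$ that nested systems exist for all large $n$.

For $j=1$, split $n$ into $O(\log n)$ powers of $\ell$ according to its digits in base $\ell$. On blocks of length at least $\sqrt n$, take the frozen forms of the code above. By symmetry, its error probability is the same for every transmitted word. Add all $O(\sqrt n)$ remaining coordinates to the list.

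For $j>1$, fix $\zeta>1$ with $\zeta H_{j-1}<H_j$. Split $x$ into blocks $x_0,\dots,x_J$, where block $t\ge1$ has length
\[
m_t=\lfloor n(\zeta-1)\zeta^{t-J-1}\rfloor
\]
and $J$ is the largest integer with $m_1\ge\sqrt n$. Then $m_1$ and the remaining length $m_0$ are $O(\sqrt n)$. On block $t\ge1$, take a nested system $S^t_1\subseteq\dots\subseteq S^t_{j-1}$ for the first $j-1$ channels, and a list $F^t$ for $W_j$ alone.

By the choice of $\zeta$, we have $|S^t_{j-1}|\le|F^{t-1}|$ for $t\ge2$ and large $n$. Pair each form of $S^t_{j-1}$ with a different form of $F^{t-1}$, and take the sum of each pair. For $i<j$, let $S_i$ consist of the coordinates of $x_0$, the list $S^1_i$, and the sums arising from $S^t_i$ for $t\ge2$. Let $S_j$ consist of $S_{j-1}$ and all unpaired forms of $F^1,\dots,F^J$. Then
\begin{align*}
|S_i|&=m_0+\textstyle\sum_t|S_i^t|\qquad(i<j),\\
|S_j|&=m_0+|S^1_{j-1}|+\textstyle\sum_t|F^t| .
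\end{align*}
Since $\sum_tm_t^\gamma=O(n^\gamma)$, condition 1) holds.

On $W_i$ with $i<j$, decode $x_1,\dots,x_J$ in this order. Knowing $x_{t-1}$ reveals $S_i^t(x_t)$. On $W_j$, decode in the reverse order. The list $F^J$ is entirely unpaired, and knowing $x_t$ reveals the paired part of $F^{t-1}(x_{t-1})$. A union bound over the $O(\log n)$ blocks gives 2). The list $S_1$ is block triangular, which gives 3) and 4). This completes the induction.

It remains to apply the parallel concatenation of \cite{HHM}. Transmission $i$ is a word $x^{(i)}$ of length $n_i$, equipped with a nested system $S^{(i)}_i\subseteq\dots\subseteq S^{(i)}_K$ for $(W_i,\dots,W_K)$. We impose $S_i^{(i)}(x^{(i)})=0$. By 3), the word can then carry $n_iI_i-O(n_i^\gamma)$ bits.

The first word carries the message, so we can take $n_1I_1=k+O(k^\gamma)$. For $i>1$, the word $x^{(i)}$ carries the values of $S_i^{(j)}\setminus S_{i-1}^{(j)}$ on $x^{(j)}$, for all $j<i$. There are at most $\bar n_{i-1}(I_{i-1}-I_i)+O(k^\gamma)$ such values, where $\bar n_i=n_1+\dots+n_i$. Hence we can choose $n_i=\Theta(k)$ with
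\[
\bar n_iI_i=\bar n_{i-1}I_{i-1}+O(k^\gamma)=k+O(k^\gamma).
\]
After $i$ transmissions over $W_i$, decode $x^{(i)},x^{(i-1)},\dots,x^{(1)}$ in this order. When $x^{(j)}$ is reached, the words already decoded have supplied all of $S_i^{(j)}(x^{(j)})$. Conditions 2) and 4) give the error probability and the complexity.

\section{Conclusion}\label{sec:concl}

A single rateless polar code was shown to achieve the capacity of every BMS channel at every length, with overhead $k^{2/3+o(1)}$ and near-linear complexity. This exponent is optimal for successive decoders built on small kernels. For a fixed family of channels with distinct capacities, the optimal single-channel exponent is attained without any degradation assumption.

The results are asymptotic, and the $o(1)$ term decays slowly. The error probability in Theorem~\ref{thm:rateless} is smaller than any inverse polynomial, but weaker than the bound $2^{-n^{\Omega(1)}}$ available at a fixed gap to capacity. Theorem~\ref{thm:converse} does not apply to all decoders. For instance, it does not cover Gaussian elimination on the BEC. Whether some other polynomial-time decoder can reach overhead $k^{1/2+o(1)}$ on all channels with one code remains open.

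\end{document}
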